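\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Stab}{Stab}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
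\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Cyclic base change for reductive groups over function fields in good degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a global function field $k$.
Let $K/k$ be a solvable extension whose degree is prime to the bad primes of $G$ and to the order of the Galois action on its based root datum.
We prove that every automorphic representation of $G$ has a weak base change to $K$.
No local hypothesis is imposed, and the degree may be divisible by the characteristic.
The main local ingredient is a fundamental lemma for congruence subgroups along ramified, possibly wildly ramified, extensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a global function field of characteristic $p$, with ring of adeles $\A$, and let $G$ be a connected reductive group over $k$.
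An automorphic representation $\pi$ of $G(\A)$ has a \textit{Satake parameter} $c(\pi_v)$ in the $L$-group ${}^LG$ at almost every place $v$.
If $K/k$ is a finite separable extension, an automorphic representation $\Pi$ of $G(\A_K)$ is called a \textit{weak base change} of $\pi$ when
\[
c(\Pi_w)=c(\pi_v)^{[K_w:k_v]}
\]
for almost all $v$ and all $w\mid v$.
Langlands' principle of functoriality predicts that $\Pi$ always exists.

For $\GL_N$ this follows from the work of L.~Lafforgue \cite{LLaf}.
For a general group, V.~Lafforgue \cite{VLaf} attaches Galois parameters to $\pi$, but his theory does not show that their restrictions to $K$ are automorphic.
Over number fields, cyclic extensions were treated with the twisted trace formula by Langlands \cite{Lan80} and Arthur--Clozel \cite{AC} for general linear groups, and by Labesse \cite{Lab} for more general groups under local conditions on $\pi$.
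Over function fields, Feng \cite{Feng} constructed base change for automorphic forms with coefficients \textit{modulo $\ell$}, along cyclic extensions of odd good prime degree $\ell\neq p$.
B\"ockle, Feng, Harris, Khare and Thorne combined this with automorphy lifting and obtained the following result for coefficients of characteristic zero.

\begin{thm}[\cite{BFHKT}]
Let $G$ be split and semisimple, and let $\pi$ be a cuspidal representation whose parameter satisfies a large image hypothesis.
Then, for every sufficiently large prime $\ell$, the representation $\pi$ has a base change along each cyclic extension of degree $\ell$.
\end{thm}

We remove the assumptions on $G$ and $\pi$, and we replace ``sufficiently large'' by an explicit condition which depends only on $G$.
Let $k_G/k$ be the finite Galois extension cut out by the Galois action on the based root datum of $G$.
We call a prime $\ell$ \textit{admissible} for $G$ if it does not divide $[k_G:k]$ and is good for $G$.
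Recall that the bad primes are $2$ for the types $B,C,D$; $2$ and $3$ for $G_2,F_4,E_6,E_7$; and $2,3,5$ for $E_8$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $K/k$ be a solvable Galois extension such that every prime divisor of $[K:k]$ is admissible for $G$.
Then every automorphic representation of $G(\A)$ has a weak base change to $G(\A_K)$.
\end{thm}

By the Feit--Thompson theorem, this covers every Galois extension of odd degree when $G$ is a symplectic, special orthogonal, spin or unitary group, and every Galois extension of degree prime to $30$ when $G=E_8$.
There is no condition on $p$, and $p$ may divide $[K:k]$.

Let us outline the proof for a cyclic extension of prime degree $\ell$ with generator $\sigma$.
It uses neither endoscopy nor the full twisted trace formula.
\begin{enumerate}
\item
After a standard reduction, every maximal torus of $G$ is a direct factor of a quasi-trivial torus up to an isogeny of degree prime to $\ell$.
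Consequently the norm relates $\sigma$-conjugacy classes to ordinary, rather than stable, conjugacy classes, and it satisfies a Hasse principle.
\item
At each non-split place we match the characteristic functions of suitable compact open subgroups, which can be taken arbitrarily small.
\item
Hecke operators at the split places isolate one system of eigenvalues, and a high power of one Iwahori--Hecke operator removes all geometric terms which are not regular elliptic.
The first device is due to Beuzart-Plessis--Liu--Zhang--Zhu \cite{BLZZ} and, over function fields, to Cai--Xu \cite{CX}.
The second goes back to Flicker--Kazhdan \cite{FK}.
\end{enumerate}
The outcome is an identity
\[
\ell^{r}\tr(\sigma\mid V_K)=\dim V
\]
between corresponding cuspidal Hecke eigenspaces over $K$ and $k$, where $r$ is the split rank of the center (Theorem \ref{thm:trace}).
Thus $V\neq0$ implies $V_K\neq0$.

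At unramified places, step (2) is a variant of Kottwitz's argument \cite{Kot}.
At ramified places we prove the following, where $G_{F,n}$ and $G_{E,m}$ are the principal congruence subgroups of a smooth model and $e_U=\vol(U)^{-1}1_U$.

\begin{thm}[Theorem \ref{thm:FL}]\label{thm:FLintro}
Let $E/F$ be a totally ramified cyclic extension of prime degree $\ell$ of non-archimedean local fields, with ramification break $t$.
If $E/F$ is wild, assume that the model has a quasi-logarithm.
Let $n>t$ and $m=t+\ell(n-t)$.
Then the conjugacy classes meeting $G_{F,n}$ correspond bijectively to the $\sigma$-conjugacy classes meeting $G_{E,m}$, and the strongly regular orbital integrals of $e_{G_{F,n}}$ equal the corresponding twisted orbital integrals of $e_{G_{E,m}}$.
\end{thm}

Here $m$ is the value at $n$ of the Herbrand function $\psi_{E/F}$.
The bound $n>t$ is sharp already for $\GL_1$.
For an involution of a general linear group in odd residual characteristic, identities of this kind were proved by Ganapathy--Varma \cite[Lemma 4.2.4]{GV} and Oi \cite[Proposition 3.4, Theorem 5.1]{Oi}.
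Yamauchi \cite{Yam} treated ramified base change for $\GL_N$ under assumptions on the residual characteristic.
We adapt the successive approximation of \cite{GV,Oi}.
In the wild case the $\sigma$-fixed subgroup is no longer transversal to the twisted orbits, so we have to construct a different slice.

Two questions remain outside the scope of this paper.
We prove nothing globally for primes which are not admissible.
Also, we compare Satake parameters and not the finer global parameters of \cite{VLaf}, which are the subject of \cite{Feng}.

Section \ref{sec:pre} treats tori, norms and Satake parameters.
Section \ref{sec:local} contains the local identities.
The trace identity is proved in Section \ref{sec:trace}, and Theorem \ref{thm:intro} in Section \ref{sec:main}.

\medbreak
\noindent{\bfseries Notation.}\quad
Representations have complex coefficients.
For a local field $F$ we write $\mcO_F$, $\mfp_F$, $\varpi_F$ and $\val_F$ for the ring of integers, its maximal ideal, a uniformizer and the normalized valuation.
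A semisimple element is \textit{strongly regular} if its centralizer is a torus.
We use the finite form ${}^LG=\widehat{G}\rtimes\Gal(k_G/k)$ of the $L$-group.
Until Theorem \ref{thm:main}, $K/k$ is cyclic of prime degree $\ell$, with generator $\sigma$.

\section{Preliminaries}\label{sec:pre}

\subsection{Maximal tori at an admissible prime}

Most of the work is done under the following assumption, which is removed in Section \ref{sec:main}.
It passes to Levi subgroups of parabolic $k$-subgroups.

\begin{hyp}\label{hyp}
The group $G_{\der}$ is simply connected, the scheme-theoretic center of $G$ is a torus, and $\ell$ is admissible for $G$.
\end{hyp}

Let $X^*$, $X_*$ and $W$ be the character lattice, the cocharacter lattice and the Weyl group of the based root datum of $G$.
Put $\Omega=W\rtimes\Gal(k_G/k)$.
A torus over an extension $F$ of $k$ is \textit{of type $G$} if its character lattice is $X^*$ with a Galois action through $\Omega$.
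Every maximal torus of $G_F$ is of type $G$.

\begin{lem}\label{lem:tori}
Assume Hypothesis \ref{hyp}.
There is a positive integer $a$ prime to $\ell$ such that, for every torus $T$ of type $G$, the $a$-th power map factors as $T\to Q\to T$ with $Q$ a quasi-trivial torus.
\end{lem}

\begin{proof}
There is a set $\Psi$ of simple roots, all of whose components are of type $A$, such that $[W:W_\Psi]$ is prime to $\ell$.
Indeed, in each simple factor we take the whole diagram in type $A$; the subdiagram $A_{n-1}$ in $B_n,C_n,D_n$; $A_4$ in $E_6,E_7$ if $\ell=5$; $A_6$ in $E_7,E_8$ if $\ell=7$; and the empty set otherwise.

Let $\alpha_{j,1},\dots,\alpha_{j,n_j-1}$ be the $j$-th component of $\Psi$, in the usual order.
By Hypothesis \ref{hyp}, the simple roots are part of a basis of $X^*$ and the simple coroots are part of a basis of $X_*$.
We may therefore choose $x_j\in X^*$ which pairs to $1$ with $\alpha_{j,1}^\vee$ and to $0$ with the other elements of $\Psi^\vee$.
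We choose $y_j\in X_*$ dually.
For $1\leq i\leq n_j$, put
\[
x_{j,i}=x_j-\sum_{h<i}\alpha_{j,h},\qquad y_{j,i}=y_j-\sum_{h<i}\alpha_{j,h}^\vee.
\]
The group $W_\Psi=\prod_jS_{n_j}$ permutes both families in the standard way.
Hence the $W_\Psi$-endomorphism
\[
\epsilon(x)=\sum_{j,i}\langle x,y_{j,i}\rangle\,x_{j,i}
\]
of $X^*$ factors through a permutation module.
We have $\epsilon(\alpha_{j,i})=x_{j,i}-x_{j,i+1}=\alpha_{j,i}$.
So $1-\epsilon$ factors through $X^*/\Z\Psi$, which is free with trivial action.
It follows that $X^*$ is a direct summand of a permutation $W_\Psi$-module.

Put $a=[\Omega:W_\Psi]$.
Multiplication by $a$ on $X^*$ factors through $\Ind_{W_\Psi}^{\Omega}X^*$, and hence through a permutation $\Omega$-module.
\end{proof}

\begin{cor}\label{cor:coh}
Assume Hypothesis \ref{hyp}, and let $T$ be a torus of type $G$ over $F$.
\begin{enumerate}
\item
If $E/F$ is cyclic of degree $\ell$, then $H^1(F,T)\to H^1(E,T)^{\Gal(E/F)}$ is bijective.
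In particular, $H^1(\Gal(E/F),T(E))=1$.
\item
Let $F=k$.
A class in $H^2(k,T)$ which vanishes over $K$ and over every $k_v$ is zero.
An element of $T(k)$ which is a norm from $T(K\otimes k_v)$ for every $v$ is a norm from $T(K)$.
\end{enumerate}
\end{cor}

\begin{proof}
By Hilbert's Theorem 90, the groups $H^1(F,T)$ and $H^1(E,T)$ are killed by $a$.
Restriction and corestriction then give (1).
In (2), the class is killed by $\ell$, and it is killed by $a$ by the Brauer--Hasse--Noether theorem applied to $Q$.
Similarly, the $\ell$-th power of the given element is a norm, and so is its $a$-th power, by the Hasse norm theorem applied to $Q$.
\end{proof}

\subsection{Norms and matching functions}

In this subsection we assume Hypothesis \ref{hyp}.
Let $F$ be $k$ or one of its completions, and let $E=K\otimes_kF$.
For $\delta\in G(E)$, put $N\delta=\delta\sigma(\delta)\cdots\sigma^{\ell-1}(\delta)$.
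Then
\begin{equation}\label{eq:norm}
N\bigl(g^{-1}\delta\sigma(g)\bigr)=g^{-1}(N\delta)g,\qquad \sigma(N\delta)=\delta^{-1}(N\delta)\delta.
\end{equation}
We call $\delta$ strongly regular if $N\delta$ is.
As in \cite{AC} for $\GL_N$, we say that $\gamma\in G(F)$ is a \textit{norm} of $\delta$ if it is conjugate to $N\delta$ under $G(E)$.

\begin{lem}\label{lem:norm}
On strongly regular elements, this relation is a bijection between the $\sigma$-conjugacy classes which have a norm and the $G(F)$-conjugacy classes of norms.
If $N\delta=\gamma\in G(F)$ is strongly regular with centralizer $T$, then $\delta\in T(E)$, and the $\sigma$-centralizer of $\delta$ in $G(E)$ is $T(F)$.
\end{lem}

\begin{proof}
The second assertion follows from \eqref{eq:norm}.
We have $H^1(\langle\sigma\rangle,T(E))=1$, by Corollary \ref{cor:coh} if $E$ is a field and by Shapiro's lemma otherwise.
So two elements $\delta$ with $N\delta=\gamma$ are $\sigma$-conjugate under $T(E)$.
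If $g\in G(E)$ and $g^{-1}\gamma g\in G(F)$, then $g\sigma(g)^{-1}$ defines a cocycle in $T(E)$, whence $g\in T(E)G(F)$.
\end{proof}

\begin{prop}[Hasse principle]\label{prop:hasse}
A strongly regular element of $G(k)$ which is a norm at every place is a norm.
A strongly regular element of $G(K)$ which has a norm at every place has a norm.
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{lem:norm} and Corollary \ref{cor:coh} (2).

Let $\delta\in G(K)$ have a norm at every place.
By \eqref{eq:norm}, the geometric conjugacy class of $N\delta$ descends to a closed $k$-subvariety $C$ of $G$.
It is a homogeneous space whose geometric stabilizers are maximal tori.
Thus $[C/G]$ is a gerbe banded by a $k$-torus $T$ of type $G$.
Its objects are $G$-torsors together with an equivariant map to $C$.
Since $C$ has points over $K$ and over every $k_v$, the class of this gerbe in $H^2(k,T)$ vanishes by Corollary \ref{cor:coh} (2).

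After choosing an object over $k$, we may identify the isomorphism classes of objects over $k$ and $K$ with $H^1(k,T)$ and $H^1(K,T)$.
The class of the point $N\delta$ is $\sigma$-invariant by \eqref{eq:norm}.
By Corollary \ref{cor:coh} (1), it comes from an object $\mathcal{P}\to C$ over $k$.
In particular, $\mathcal{P}$ becomes trivial over $K$.
Its image in $H^1(k,G/G_{\der})$ is killed by $\ell$ and by $[k_G:k]$, so it is trivial.
Harder's theorem \cite{Har75} says that $H^1(k,G_{\der})=1$.
Hence $\mathcal{P}$ has a $k$-point, and the image of this point in $C(k)$ is $G(K)$-conjugate to $N\delta$.
\end{proof}

Now let $F=k_v$, $f\in C_c^\infty(G(F))$ and $\phi\in C_c^\infty(G(E))$.
For strongly regular $\gamma$ and $\delta$, put
\[
O_\gamma(f)=\int_{G_\gamma(F)\backslash G(F)}f(g^{-1}\gamma g)\,d\dot g,\qquad
TO_\delta(\phi)=\int_{G_{\delta\sigma}(F)\backslash G(E)}\phi(g^{-1}\delta\sigma(g))\,d\dot g,
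\]
where $G_\gamma$ is the centralizer and $G_{\delta\sigma}$ the $\sigma$-centralizer.
When these two groups coincide, we give them the same Haar measure.

\begin{defn}
We say that $\phi$ and $f$ \textit{match} if the following hold for strongly regular elements:
\begin{enumerate}
\item[(M1)] $TO_\delta(\phi)=O_\gamma(f)$ whenever $N\delta=\gamma\in G(F)$;
\item[(M2)] if $TO_\delta(\phi)\neq0$, then $\delta$ has a norm;
\item[(M3)] if $O_\gamma(f)\neq0$, then $\gamma$ is a norm.
\end{enumerate}
\end{defn}

If $v$ splits in $K$, we write $G(E)=G(F)^\ell$ with $\sigma(g_1,\dots,g_\ell)=(g_2,\dots,g_\ell,g_1)$.
A change of variables shows that $f_1\otimes\cdots\otimes f_\ell$ matches $f_1*\cdots*f_\ell$; see \cite[Chapter 1, \S5]{AC}.

\subsection{Satake parameters and split places}

Here $G$ is arbitrary.
By \cite{Lan79}, the automorphic representations of $G(\A)$ are the irreducible subquotients of the normalized inductions $\Ind_P^G\tau$.
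Here $P$ is a parabolic $k$-subgroup, possibly $G$ itself, and $\tau$ is a cuspidal representation, not necessarily unitary, of its Levi quotient $M$.
The Satake parameters of such a subquotient are almost everywhere the images of those of $\tau$.

An \textit{unramified twist} of $\tau$ is its twist by a character $\prod_i|\chi_i|^{s_i}$, where the $\chi_i$ are $k$-rational characters of $M$ and $s_i\in\C$.

\begin{thm}[{\cite[Th\'eor\`eme 12.3]{VLaf}}]\label{thm:VL}
Fix a prime $\ell'\neq p$ and an isomorphism $\C\cong\overline{\Q}_{\ell'}$.
Let $\tau$ be a cuspidal representation of $M(\A)$ with central character of finite order.
Then there is a continuous $L$-homomorphism $\rho\colon\Gal(k^{\mathrm{sep}}/k)\to{}^LM(\overline{\Q}_{\ell'})$ such that, for almost all $v$, $\rho$ is unramified at $v$ and the semisimple part of $\rho(\Fr_v)$ lies in $c(\tau_v)$.
\end{thm}

\begin{lem}\label{lem:split}
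Let $\pi$ and $\Pi$ be automorphic representations of $G(\A)$ and $G(\A_K)$.
Suppose that $c(\Pi_w)=c(\pi_v)$ for almost all places $v$ which split in $K$ and all $w\mid v$.
Then $\Pi$ is a weak base change of $\pi$.
\end{lem}

\begin{proof}
The representation $\pi$ is induced, up to taking a subquotient, from an unramified twist of some $\tau$ as in Theorem \ref{thm:VL}.
The twist multiplies $c(\tau_v)$ by $z^{\deg v}$, where $z$ is a Galois-invariant element of the center of $\widehat{M}(\C)$.
In the same way $\Pi$ gives an element $z'$.
By Cassels' embedding theorem \cite{Cas76}, we can choose $\ell'$ and $\C\cong\overline{\Q}_{\ell'}$ so that the eigenvalues of $z$ and $z'$ in a faithful representation are units.
Then $z^{\deg}$ and $z'^{\deg}$ extend continuously to the Galois groups.
We obtain continuous Galois parameters $\rho$ and $\rho'$, with values in ${}^LG$, for $\pi$ and $\Pi$.

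Let $\chi$ be a regular function on ${}^LG$ which is invariant under $\widehat{G}$-conjugation.
The places of $K$ which are split over $k$ have density one.
By the Chebotarev density theorem, $\chi\circ\rho=\chi\circ\rho'$ on $\Gal(k^{\mathrm{sep}}/K)$.
Since such functions separate the semisimple $\widehat{G}$-classes, the lemma follows.
\end{proof}

\section{Twisted orbital integrals of congruence subgroups}\label{sec:local}

Let $E/F$ be a cyclic extension of degree $\ell$ of non-archimedean local fields of residual characteristic $p$.
Let $\mcG$ be a smooth affine $\mcO_F$-model of a connected reductive $F$-group $G$, and put $\mfg=\Lie\mcG$.
For $n\geq1$, let $G_{F,n}$ be the kernel of $\mcG(\mcO_F)\to\mcG(\mcO_F/\mfp_F^n)$, and define $G_{E,n}$ similarly using $\mfp_E^n$.
We write $\mcG^{(n)}$ for the $n$-fold dilatation of $\mcG$ along the identity.
It is a smooth affine model with connected special fiber, Lie algebra $\varpi_F^n\mfg$ and group of integral points $G_{F,n}$.
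Whenever Hypothesis \ref{hyp} is assumed, $F$ is a completion of $k$.

For a torus $T$ and a set $\mathcal{X}$ on which $T(F)$ acts with compact open stabilizers, put
\[
|\mathcal{X}|_T=\sum_{x\in T(F)\backslash\mathcal{X}}\vol(\Stab_{T(F)}x)^{-1}.
\]

\subsection{Unramified extensions}

We follow Kottwitz \cite{Kot}.
The additional point is that an auxiliary integer in his construction can be chosen so that his correspondence of classes becomes the one of Lemma \ref{lem:norm}.

\begin{prop}\label{prop:unram}
Assume Hypothesis \ref{hyp}.
If $E/F$ is unramified and $\mcG$ has connected special fiber, then $e_{\mcG(\mcO_E)}$ and $e_{\mcG(\mcO_F)}$ match.
\end{prop}

\begin{proof}
Let $L$ be the completed maximal unramified extension of $F$, with Frobenius $\Fr$.
For an $F$-torus $T$, put $B(T)=T(L)/\{s\,\Fr(s)^{-1}\mid s\in T(L)\}$.
If $Q$ is quasi-trivial, valuations identify $B(Q)$ with a free abelian group, and compact elements of $Q(F)$ have trivial class.
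Lemma \ref{lem:tori} therefore gives the following for $T$ of type $G$.
\begin{itemize}
\item[($*$)] If a nonzero multiple of $\beta\in B(T)$ is the class of a compact element of $T(F)$, then $a\beta=0$.
\end{itemize}

Choose positive integers $i,j$ with $\Fr^j|_E=\sigma$, $ij\equiv1\bmod\ell$ and $a\mid i$.
For $\delta\in G(E)$, put $\delta'=\delta\sigma(\delta)\cdots\sigma^{i-1}(\delta)$.
Let $\Gamma_\delta$ be the abelian subgroup of $G(L)\rtimes\langle\Fr\rangle$ generated by $\Fr^\ell$ and $\delta\Fr^j$.
We have
\[
N\delta=(\delta\Fr^j)^\ell\,\Fr^{-j\ell},\qquad \delta'\Fr=(\delta\Fr^j)^i\,\Fr^{1-ij}.
\]
This change of generators has determinant one.
So $\Gamma_\delta=\langle N\delta,\delta'\Fr\rangle$, and moreover $(\delta'\Fr)^\ell=(N\delta)^i\Fr^\ell$.

We prove (M1).
Let $N\delta=\gamma\in G(F)$, with centralizer $T$.
We may assume that $\gamma$ is compact, since otherwise both integrals vanish.
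Put $\mathcal{X}=G(L)/\mcG(\mcO_L)$.
By Lang's theorem, the fixed points of $\Fr$ and $\Fr^\ell$ in $\mathcal{X}$ are $G(F)/\mcG(\mcO_F)$ and $G(E)/\mcG(\mcO_E)$.
Hence the two integrals are $|\mathcal{X}^{\langle\gamma,\Fr\rangle}|_T$ and $|\mathcal{X}^{\Gamma_\delta}|_T$.
In $B(T)$ we have $\ell[\delta]=[\gamma]$, so $[\delta']=i[\delta]=0$ by ($*$).
Thus $\delta'\Fr=s\Fr s^{-1}$ for some $s\in T(L)$, and translation by $s$ is a $T(F)$-equivariant bijection between the two fixed point sets.

For (M2), we may assume that $\delta\in\mcG(\mcO_E)$.
Lang's theorem gives $g\in\mcG(\mcO_L)$ with $\delta'\Fr=g\Fr g^{-1}$.
Then $\gamma=g^{-1}(N\delta)g$ commutes with $\Fr$, so it lies in $G(F)$.
We also have $(N\delta)^i\Fr^\ell=g\Fr^\ell g^{-1}$.
Apply ($*$) over $E$ to the centralizer $T'$ of $N\delta$.
This gives $s\in T'(L)$ with $(N\delta)^i\Fr^\ell=s\Fr^\ell s^{-1}$.
So $s^{-1}g$ lies in $G(E)$ and conjugates $N\delta$ to $\gamma$.

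For (M3), note that compact elements of a quasi-trivial torus are norms from $E$.
So if $\gamma\in T(F)$ is compact, then $\gamma^a$ and $\gamma^\ell$ are norms from $T(E)$, and hence so is $\gamma$.
\end{proof}

\subsection{Quasi-logarithms}

A \textit{quasi-logarithm} of $\mcG$ is a morphism $\lambda\colon\mcG\to\mfg$ of $\mcO_F$-schemes which is equivariant for conjugation and satisfies $\lambda(1)=0$ and $d\lambda_1=\mathrm{id}$.
The same definition applies over a field.
For $\GL_N$ we can take $g\mapsto g-1$.
Such maps were used by Bardsley--Richardson \cite{BR} and Kazhdan--Varshavsky \cite{KV}.

\begin{lem}\label{lem:qlog}
Assume Hypothesis \ref{hyp} with $\ell=p$.
Then $G_F$ has a smooth affine model with a quasi-logarithm.
\end{lem}

\begin{proof}
A quasi-logarithm over $F$ extends to $\mcG^{(n)}$ for large $n$, because rescaling multiplies its terms of order at least two by multiples of $\varpi_F^n$.
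It amounts to an equivariant linear section of $\mathfrak{m}\to\mathfrak{m}/\mathfrak{m}^2$, where $\mathfrak{m}\subset F[G]$ is the augmentation ideal.
So we may work over $\overline{F}$.

Existence is invariant under central isogenies of degree prime to $p$.
In one direction we pull back.
In the other, let $D$ be the kernel, choose a regular class function $\chi$ with $\chi(1)=1$ which vanishes on $D\smallsetminus\{1\}$, and take $\sum_{z\in D}\chi(zg)^2\lambda(zg)$.
As $p$ is good, the simple factors not of type $A$ have centers of order prime to $p$, and we may split them off.
Up to isogeny, each of them has a representation with nondegenerate trace form on its Lie algebra \cite[I.5.3]{SS}.
The orthogonal projection of $g-1$ is then a quasi-logarithm.

There remains the case where $G_{\der}=\prod\SL_{n_j}$ and the center of $G$ is a torus.
The standard representations extend to $G$ and embed it in $H=\prod\GL_{n_j}\times G/G_{\der}$.
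Since $G\cap Z(H)=Z(G)$ is smooth, counting dimensions gives $\Lie H=\Lie G+\Lie Z(H)$.
So there is an equivariant projection $\Lie H\to\Lie G$, which we compose with a quasi-logarithm of $H$.
\end{proof}

\subsection{Ramified extensions}

Let $E/F$ be totally ramified.
The field $F$ may have characteristic zero.
Put $t=\val_E(\sigma(\varpi_E)/\varpi_E-1)$, so that $t=0$ exactly when $\ell\neq p$.
If $\ell=p$, we assume that $\mcG$ has a quasi-logarithm.
Fix $n>t$ and put $m=t+\ell(n-t)$.
We use two standard facts (see \cite[Chapters IV and V]{Ser}):
\begin{gather}
\val_E(\sigma(x)-x)=\val_E(x)+t\quad\text{if }\ell\nmid\val_E(x),\label{eq:ram}\\
\Tr(\mfp_E^m)=\mfp_F^n,\qquad\Tr(\mfp_E^{m+1})=\mfp_F^{n+1}.\label{eq:tr}
\end{gather}

Formal coordinates on $\mcG$ give $\sigma$-equivariant bijections of sets
\begin{equation}\label{eq:coord}
G_{E,1}/G_{E,j}\cong\mfg\otimes\mfp_E/\mfp_E^j.
\end{equation}
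If $y,y'\in G_{E,1}$ have coordinates $Y\equiv Y'\bmod\mfp_E^j$, then the class of $y^{-1}y'$ in $G_{E,j}/G_{E,j+1}=\mfg\otimes\mfp_E^j/\mfp_E^{j+1}$ is $Y'-Y$.
We also have $[G_{E,i},G_{E,j}]\subset G_{E,i+j}$.

Our slice is the image of the following map.

\begin{lem}\label{lem:slice}
There is a map $u\colon G_{F,n}\to G_{E,m}$ with the following properties.
\begin{enumerate}
\item We have $Nu(\gamma)=\gamma$.
\item If $\gamma,\gamma'\in G_{F,n}$ and $h\in G(E)$ satisfy $h^{-1}\gamma h=\gamma'$, then $h^{-1}u(\gamma)h=u(\gamma')$.
\item For $i\geq0$, the set $u(\gamma G_{F,n+i})$ is contained in $u(\gamma)G_{E,m+\ell i}$ and meets every coset of $G_{E,m+\ell i+1}$ in it.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\ell\neq p$, so that $m=\ell n$.
Let $u(\gamma)=\gamma^{1/\ell}$, formed in the pro-$p$ group $G_{F,n}$.
This is a limit of powers of $\gamma$, so (1) and (2) hold.
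Moreover $u(\gamma G_{F,n+i})=u(\gamma)G_{F,n+i}$.
This gives (3), since $E$ and $F$ have the same residue field.

Suppose that $\ell=p$.
We use the quasi-logarithm $\lambda$ as formal coordinates, and we write $\e$ for its formal inverse.
In a faithful representation of $G$, the map $\e$ is a power series which converges on $\mfg\otimes\mfp_E$ and whose homogeneous components are $G$-equivariant.

Let $z_1,\dots,z_\ell$ be scalar indeterminates, and let $X$ be the formal variable in $\mfg$.
Every element $g$ fixes $\lambda(g)$ under the adjoint action.
Hence $\e(z_1X)$ fixes $z_1X$, so it fixes $X$, and so it commutes with $\e(z_2X)$.
Therefore
\[
\lambda\bigl(\e(z_1X)\cdots\e(z_\ell X)\bigr)=(z_1+\dots+z_\ell)X+\sum_{d\geq2}P_d(z_1,\dots,z_\ell;X),
\]
where $P_d$ is \textit{symmetric} in the $z_i$.
It has coefficients in $\mcO_F$, is homogeneous of degree $d$ both in $z$ and in $X$, and is equivariant in $X$.

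By \eqref{eq:tr}, there is $\theta\in E$ with $\val_E(\theta)=m$ and $\Tr\theta=\varpi_F^n$.
Substitute $z_i=\sigma^{i-1}(\theta)$, and group the monomials of degree $d\geq2$ into orbits under cyclic permutation.
A free orbit contributes an element of $\Tr(\mfp_E^{dm})\subset\mfp_F^{n+1}$.
A fixed monomial contributes a power of $N_{E/F}(\theta)$, and $\val_F N_{E/F}(\theta)=m>n$.
Thus, for $X\in\mfg$,
\[
\lambda\bigl(N\e(\theta X)\bigr)=\varpi_F^n\,\nu(X),\qquad \nu(X)=X+\varpi_F\sum_{d\geq2}\nu_d(X),
\]
where the $\nu_d$ are equivariant homogeneous polynomial maps over $\mcO_F$ which tend to zero.
By successive approximation, $\nu$ has an inverse given by a power series of the same form.
In particular, $\nu$ is a bijection of $\mfg$ which permutes the cosets of each $\varpi_F^i\mfg$.
Define
\[
u(\gamma)=\e\bigl(\theta\,\nu^{-1}(\varpi_F^{-n}\lambda(\gamma))\bigr).
\]
Property (1) holds by construction.
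Property (2) follows term by term from the equivariance of $\lambda$ and of the homogeneous components of $\nu^{-1}$ and $\e$.
If $u(\gamma)=\e(\theta X)$, then $u(\gamma G_{F,n+i})=\e(\theta X+\theta\varpi_F^i\mfg)$, which gives (3).
\end{proof}

Let $J$ be the inverse image in $G_{E,1}$ of the fixed subgroup $(G_{E,1}/G_{E,m})^\sigma$.
It acts on $G_{E,m}$ by $\sigma$-conjugation, and $J\cap G(F)=G_{F,1}$.

\begin{prop}\label{prop:descent}
Every $\delta\in G_{E,m}$ is $\sigma$-conjugate under $J$ to an element of $u(G_{F,n})$.
Moreover, $[J:G_{E,m}]=[G_{F,1}:G_{F,n}]$.
\end{prop}

\begin{proof}
Suppose that $\delta\in u(\gamma)G_{E,j}$ with $j\geq m$.
This holds for $j=m$ and $\gamma=1$.
We show how to pass from $j$ to $j+1$.

If $j=m+\ell i$ for some $i$, then Lemma \ref{lem:slice} (3) gives $\gamma'\in\gamma G_{F,n+i}$ with $\delta\in u(\gamma')G_{E,j+1}$.

Otherwise $j-t$ is positive and prime to $\ell$.
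Let $y\in G_{E,j-t}$ have coordinates $\varpi_E^{j-t}Y$ with $Y\in\mfg$.
By \eqref{eq:ram}, $y^{-1}\sigma(y)$ lies in $G_{E,j}$, and its class modulo $G_{E,j+1}$ takes every value as $Y$ varies.
In particular $y\in J$.
Since $m>t$, the commutator of $y$ and $\delta$ lies in $G_{E,j-t+m}\subset G_{E,j+1}$.
Hence
\[
y^{-1}\delta\sigma(y)\equiv\delta\cdot y^{-1}\sigma(y)\mod G_{E,j+1},
\]
and we can choose $Y$ so that this element lies in $u(\gamma)G_{E,j+1}$.

The corrections tend to $1$ as $j\to\infty$, and $u$ is continuous by Lemma \ref{lem:slice} (3).
This proves the first assertion.

Let $q$ be the cardinality of the residue field.
From $E=\bigoplus_{0\leq i<\ell}F\varpi_E^i$ and \eqref{eq:ram}, we get
\[
(\mfp_E/\mfp_E^m)^\sigma=(\mfp_F+\mfp_E^{m-t})/\mfp_E^m.
\]
As $m-t=\ell(n-t)$, this group has order $q^{n-t-1}q^t=q^{n-1}$.
By \eqref{eq:coord}, both indices equal $q^{(n-1)\dim G}$.
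\end{proof}

\begin{thm}\label{thm:FL}
The map $u$ induces a bijection from the $G(F)$-conjugacy classes meeting $G_{F,n}$ to the $\sigma$-conjugacy classes of $G(E)$ meeting $G_{E,m}$.
For strongly regular $\gamma\in G_{F,n}$, we have
\[
TO_{u(\gamma)}(e_{G_{E,m}})=O_\gamma(e_{G_{F,n}}).
\]
Under Hypothesis \ref{hyp}, the functions $e_{G_{E,m}}$ and $e_{G_{F,n}}$ match.
\end{thm}

\begin{proof}
For $\gamma,\gamma'\in G_{F,n}$ and $h\in G(E)$, we claim that
\begin{equation}\label{eq:key}
h^{-1}u(\gamma)\sigma(h)=u(\gamma')\iff h\in G(F)\text{ and }h^{-1}\gamma h=\gamma'.
\end{equation}
The implication from right to left is Lemma \ref{lem:slice} (2).
Conversely, taking norms gives $h^{-1}\gamma h=\gamma'$.
Then $h^{-1}u(\gamma)h=u(\gamma')$, and so $\sigma(h)=h$.
The bijection follows from \eqref{eq:key} and Proposition \ref{prop:descent}.

Let $\gamma$ be strongly regular with centralizer $T$.
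By \eqref{eq:key}, $T(F)$ is the $\sigma$-centralizer of $u(\gamma)$.
Put
\begin{align*}
\mathcal{A}&=\{g\in G(E)\mid g^{-1}u(\gamma)\sigma(g)\in G_{E,m}\},\\
\mathcal{B}&=\{h\in G(F)\mid h^{-1}\gamma h\in G_{F,n}\}.
\end{align*}
Proposition \ref{prop:descent} and \eqref{eq:key} show that $\mathcal{A}=\mathcal{B}J$.
So $\mathcal{A}/J=\mathcal{B}/G_{F,1}$ as $T(F)$-sets, and
\[
TO_{u(\gamma)}(e_{G_{E,m}})=[J:G_{E,m}]\,|\mathcal{A}/J|_T=[G_{F,1}:G_{F,n}]\,|\mathcal{B}/G_{F,1}|_T=O_\gamma(e_{G_{F,n}}).
\]

Now assume Hypothesis \ref{hyp}.
Conditions (M2) and (M3) follow from the bijection.
Suppose that $N\delta=\gamma\in G(F)$ and that one of the integrals in (M1) is nonzero.
By Lemma \ref{lem:norm} and its proof, we may conjugate under $G(F)$ so that $\gamma\in G_{F,n}$, and then $\delta$ is $\sigma$-conjugate to $u(\gamma)$ under $T(E)$.
This proves (M1).
\end{proof}

\section{Evaluation of the trace of $\sigma$ on a Hecke eigenspace}\label{sec:trace}

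Throughout this section we assume Hypothesis \ref{hyp}.

\subsection{Statement of the identity}\label{sec:setup}

Fix a place $v_0$ which splits in $K$ and at which $G$ is split.
There are infinitely many such places.
Let $S$ be a finite set of places containing $v_0$, outside which $K/k$ is unramified and $G$ has a reductive model $\mcG$.
We choose compact open subgroups $U_v\subset G(k_v)$ and $U_{K,v}\subset G(K\otimes k_v)$ as follows.
\begin{itemize}
\item For $v\notin S$, they are the groups of integral points of $\mcG$.
\item For split $v\in S$, we take any $U_v$ and put $U_{K,v}=U_v^\ell$. We require $I=U_{v_0}$ to be an Iwahori subgroup.
\item For non-split $v\in S$, we take a pair as in Proposition \ref{prop:unram} or Theorem \ref{thm:FL}.
\end{itemize}
In the last case $U_v$ can be arbitrarily small, by the use of the models $\mcG^{(n)}$ and of Lemma \ref{lem:qlog}.
At every place, $e_{U_{K,v}}$ matches $e_{U_v}$.
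Put $U=\prod U_v$ and $U_K=\prod U_{K,v}$.

Let $A_G$ be the maximal split central torus of $G$, and let $r=\dim A_G$.
It remains maximal over $K$, because $K\cap k_G=k$.
Let $\Xi\subset A_G(k_{v_0})$ be the lattice obtained by evaluating the cocharacters of $A_G$ at a uniformizer, and let $\Xi'$ be its subgroup of $\ell$-th powers.
Using $\A\subset\A_K$, put
\[
[G]=G(k)\Xi'\backslash G(\A),\qquad [G_K]=G(K)\Xi\backslash G(\A_K).
\]
We let $\sigma$ act on functions on $[G_K]$ by $(\sigma\varphi)(x)=\varphi(\sigma^{-1}x)$.

Let $\T$ be the restricted tensor product of the spherical Hecke algebras at the places $v\notin S$ which split in $K$.
Let $\T_K$ be the corresponding algebra for the places of $K$ above them.
Multiplication of the $\ell$ factors above each $v$ defines a surjective homomorphism $b\colon\T_K\to\T$.
For a character $c\colon\T\to\C$, put $c_K=c\circ b$.

We call $c$ \textit{Eisenstein} if it occurs in $(\Ind_P^G\tau)^U$ for some proper parabolic subgroup $P$ and some cuspidal $\tau$, and we use the same term over $K$.
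Let $V$ be the $c$-eigenspace in the cusp forms on $[G]/U$, and let $V_K$ be the $c_K$-eigenspace in the cusp forms on $[G_K]/U_K$.
These spaces of cusp forms are finite-dimensional and consist of compactly supported functions, by a theorem of Harder (see \cite[I.2.9]{MW}).
The space $V_K$ is stable under $\sigma$.

\begin{thm}\label{thm:trace}
If neither $c$ nor $c_K$ is Eisenstein, then
\[
\ell^{r}\tr(\sigma\mid V_K)=\dim V.
\]
\end{thm}

\subsection{Isolation of an eigenspace}

The next lemma is a form of the theorem of Cai--Xu \cite{CX}.
We include the argument, since we use only the split places.
It applies equally to $\T_K$ and $V_K$.

\begin{lem}\label{lem:isolate}
If $c$ is not Eisenstein, there is $h\in\T$ with $c(h)=1$ which acts on $L^2([G]/U)$ as the orthogonal projection onto $V$.
\end{lem}

\begin{proof}
The orthogonal complement of the cusp forms is the closed span of the pseudo-Eisenstein series attached to cuspidal data $(P,\tau)$ with $P\neq G$ \cite[II.1, II.2]{MW}.
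Let $M$ be the Levi quotient of $P$, and let $\Lambda_M$ be the complex diagonalizable group of characters of $M(\A)/M(\A)^1\Xi'$.
Up to twisting by $\Lambda_M$, only finitely many data contribute at level $U$.
This follows from the finiteness of $P(\A)\backslash G(\A)/U$ and Harder's theorem for $M$.

For each such datum, the Hecke eigenvalues of the twists of $\tau$ define a homomorphism $\T\to\C[\Lambda_M]$.
Its kernel annihilates the associated pseudo-Eisenstein series.
This homomorphism is finite.
Indeed, at one place occurring in $\T$, the group $\Lambda_M$ maps with finite kernel to the torus of unramified characters of a minimal Levi subgroup, and that torus is finite over the spectrum of the spherical Hecke algebra.
By the lying-over theorem, a character of $\T$ which vanishes on the kernel is Eisenstein.
So the kernel contains an element on which $c$ takes the value $1$.

The product of these finitely many elements kills the complement of the cusp forms.
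The algebra $\T$ acts semisimply on the finite-dimensional space of cusp forms, so one more factor removes the eigenspaces other than $V$.
\end{proof}

\subsection{Comparison of the kernels}

Let $A$ be a split maximal torus of $G$ over $k_{v_0}$ whose apartment contains the chamber of $I$.
Choose a cocharacter $\mu$ of $A$ such that $\langle\chi,\mu\rangle\neq0$ for every nonzero $\chi$ which is a sum of distinct roots.
For $j\geq0$, let $\eta_j$ be the characteristic function of $I\mu(\varpi_{v_0})^jI$ divided by its volume.
By the Iwahori--Matsumoto presentation, $\eta_1$ is invertible in the Iwahori--Hecke algebra and $\eta_j=\eta_1^{j}$.
For $j\geq1$, every element of the support of $\eta_j$ is conjugate to an element of $\mu(\varpi_{v_0})^jA(\mcO_{v_0})$ (see \cite{Cas77}).
Such elements are strongly regular, because $\mu$ has trivial stabilizer in $W$.

For $\tilde h\in\T_K$, define functions $\phi_j$ on $G(\A_K)$ and $f_j$ on $G(\A)$ as follows.
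At the split places outside $S$ they are $\tilde h$ and $b(\tilde h)$.
At $v_0$ they are $\eta_j\otimes e_I\otimes\cdots\otimes e_I$ and $\eta_j$.
Elsewhere they are $e_{U_{K,v}}$ and $e_{U_v}$.
They act on $L^2([G_K])$ and $L^2([G])$ with kernels
\[
\widetilde{\mathcal{K}}_j(x,y)=\sum_{\xi\in\Xi}\sum_{\delta\in G(K)}\phi_j(x^{-1}\xi\delta y),\qquad
\mathcal{K}_j(x,y)=\sum_{\xi\in\Xi}\sum_{\gamma\in G(k)}f_j(x^{-1}\xi^\ell\gamma y).
\]

\begin{prop}\label{prop:kernel}
For fixed $\tilde h$ and all sufficiently large $j$, we have
\[
\ell^r\int_{[G_K]}\widetilde{\mathcal{K}}_j(x,\sigma x)\,dx=\int_{[G]}\mathcal{K}_j(x,x)\,dx,
\]
and both integrals converge absolutely.
\end{prop}

\begin{proof}
By linearity, we may assume that $\tilde h$ is a pure tensor of nonnegative functions.
We first prove the identity in $[0,\infty]$, for every $j\geq1$.

Because of the components at $v_0$, only strongly regular $\gamma$ and $\delta$ contribute.
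For $\delta$ we use here that the first component of the norm of an element of the support lies in $I\mu(\varpi_{v_0})^jI$.
Fix $\xi\in\Xi$.
The translates $\phi_j(\xi\,\cdot)$ and $f_j(\xi^\ell\,\cdot)$ match at every place.
We unfold the two integrals into sums over $\sigma$-conjugacy classes and conjugacy classes.
By (M2), (M3) and Proposition \ref{prop:hasse}, only the classes which have a norm, or are a norm, contribute.
By Lemma \ref{lem:norm}, they are paired bijectively, with representatives satisfying $N\delta=\gamma$.
If $T$ is the centralizer of $\gamma$, the two corresponding terms are
\begin{gather*}
\vol\bigl(T(k)\Xi\backslash T(\A)\bigr)\prod_vTO_\delta\bigl(\phi_j(\xi\,\cdot)_v\bigr),\\
\vol\bigl(T(k)\Xi'\backslash T(\A)\bigr)\prod_vO_\gamma\bigl(f_j(\xi^\ell\,\cdot)_v\bigr).
\end{gather*}
The products agree by (M1), and $[\Xi:\Xi']=\ell^r$.
This gives the identity.

It remains to show that the right-hand side is finite for large $j$.
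Suppose that $f_j(x^{-1}\xi^\ell\gamma x)\neq0$ and that $\gamma$ lies in a proper parabolic $k$-subgroup $P$.
Let $d\in k^\times$ be the determinant of $\Ad(\gamma)$ on the Lie algebra of the unipotent radical of $P$.
For $v\neq v_0$, the valuations of the eigenvalues of $\Ad(\gamma)$ are bounded independently of $j$, and they vanish outside a fixed finite set of places.
By the product formula, $\val_{v_0}(d)$ is bounded independently of $j$.
On the other hand, $P$ contains the centralizer of $\gamma$, which is conjugate to $A$ over $k_{v_0}$.
Hence $\val_{v_0}(d)=j\langle\chi,\mu\rangle$ for a nonzero sum $\chi$ of distinct roots.
This is impossible for large $j$.

So for large $j$, no contributing $\gamma$ lies in a proper parabolic $k$-subgroup.
We now use a standard consequence of reduction theory \cite{Har69}.
If $x$ lies in a Siegel set, some simple root is sufficiently large on $x$, and $x^{-1}\gamma x$ lies in a fixed compact set modulo the center, then $\gamma$ belongs to the corresponding maximal parabolic subgroup.
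Therefore $\mathcal{K}_j(x,x)$ has compact support on $[G]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Take $\tilde h_1\in\T_K$ and $h_2\in\T$ as in Lemma \ref{lem:isolate}, for $c_K$ and $c$ respectively.
Choose $\tilde h_2$ with $b(\tilde h_2)=h_2$, and put $\tilde h=\tilde h_1\tilde h_2$.
Then $\tilde h$ and $b(\tilde h)$ act as the orthogonal projections onto $V_K$ and $V$.

Let $\widetilde R$ and $R$ be the invertible operators on $V_K$ and $V$ given by $\eta_1\otimes e_I\otimes\cdots\otimes e_I$ and $\eta_1$.
The functions $\phi_j$ and $f_j$ act as the two projections followed by $\widetilde R^j$ and $R^j$.
These operators have finite rank, so Proposition \ref{prop:kernel} says that
\[
\ell^r\tr(\widetilde R^j\sigma\mid V_K)=\tr(R^j\mid V)
\]
for all large $j$.
By the Cayley--Hamilton theorem, the difference of the two sides satisfies a linear recurrence with nonzero constant term.
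Hence it also vanishes for $j=0$.
\end{proof}

\section{Existence of base change}\label{sec:main}

\begin{prop}\label{prop:main}
Under Hypothesis \ref{hyp}, every automorphic representation $\pi$ of $G(\A)$ has a weak base change to $G(\A_K)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:split}, it suffices to obtain the correct Satake parameters at almost all split places.
We use induction on $\dim G$.
Suppose first that, at almost all split places, the parameters of $\pi$ are those of some $\Ind_P^G\tau$ with $P\neq G$.
Then we take a weak base change of $\tau$, induce it, and pass to an irreducible subquotient.

Otherwise $\pi$ is cuspidal.
Choose the data of Section \ref{sec:setup} so that $\pi$ is unramified at $v_0$ and $\pi^U\neq0$.
Unramified twists are compatible with base change, so we may assume that $\Xi'$ acts trivially on $\pi$.
The character $c$ of $\T$ defined by $\pi$ is not Eisenstein, and $V\neq0$.
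If $c_K$ is Eisenstein, it belongs to an automorphic representation of $G(\A_K)$ by definition.
If it is not, then $V_K\neq0$ by Theorem \ref{thm:trace}, and $c_K$ belongs to a cuspidal representation.
\end{proof}

The trace identity also gives a partial converse.

\begin{cor}
In the setting of Section \ref{sec:setup}, suppose that $c_K$ is not Eisenstein and that $\tr(\sigma\mid V_K)\neq0$.
The latter holds, for instance, if $\ell\nmid\dim V_K$.
Then every cuspidal representation contributing to $V_K$ is a weak base change from $k$.
\end{cor}

\begin{proof}
Either $c$ is Eisenstein, or $V\neq0$ by Theorem \ref{thm:trace}.
In both cases $c$ belongs to an automorphic representation, and Lemma \ref{lem:split} applies.
\end{proof}

We now drop Hypothesis \ref{hyp}.
We need the following result of Labesse and Schwermer, which holds over every global field.

\begin{thm}[\cite{LS}]\label{thm:LS}
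Let $H\subset H'$ be connected reductive groups with the same derived group.
The restriction of a cuspidal representation of $H'(\A)$ to $H(\A)$ contains a cuspidal representation.
Every cuspidal representation of $H(\A)$ occurs in such a restriction.
\end{thm}

In this situation, the Satake parameters correspond almost everywhere under ${}^LH'\to{}^LH$, because an unramified principal series restricts to an unramified principal series.

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over $k$.
Let $K/k$ be a solvable Galois extension such that every prime divisor of $[K:k]$ is admissible for $G$.
Then every automorphic representation $\pi$ of $G(\A)$ has a weak base change to $G(\A_K)$.
\end{thm}

\begin{proof}
Weak base change is transitive, and admissibility is preserved by extension of the base field.
So we may assume that $K/k$ is cyclic of prime degree $\ell$.
Passing to a Levi subgroup, we may also assume that $\pi$ is cuspidal.

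Suppose first that $G_{\der}$ is simply connected.
Embed the center $Z(G)$ in a $k$-torus $Z'$ split by $k_G$, and put $G'=(G\times Z')/Z(G)$.
Then $G'$ contains $G$, has the same derived group, and satisfies Hypothesis \ref{hyp}.
By Theorem \ref{thm:LS}, $\pi$ occurs in the restriction of a cuspidal representation $\pi'$ of $G'(\A)$.
By Proposition \ref{prop:main}, $\pi'$ has a weak base change.
This is a subquotient of a representation induced from a cuspidal representation $\tau'$ of a Levi subgroup $M'$ of $G'_K$.
By Theorem \ref{thm:LS} again, the restriction of $\tau'$ to $M'\cap G_K$ contains a cuspidal representation $\tau$.
Any irreducible subquotient of the induction of $\tau$ to $G(\A_K)$ is a weak base change of $\pi$.

In general, choose a $z$-extension
\[
1\to Z_1\to G_1\to G\to1,
\]
where $G_{1,\der}$ is simply connected and $Z_1$ is a quasi-trivial torus split by $k_G$.
Then $\ell$ is admissible for $G_1$.
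The map $G_1\to G$ is surjective on rational and adelic points, over both $k$ and $K$, and the same holds for Levi subgroups.
By the previous case, the pullback of $\pi$ has a weak base change $\Pi_1$.
Its Satake parameters show that $Z_1(K_w)$ acts trivially for almost all $w$.
By weak approximation, $Z_1(\A_K)$ acts trivially on $\Pi_1$, and hence on the cuspidal representation from which it is induced.
Thus $\Pi_1$ descends to an automorphic representation of $G(\A_K)$, which is a weak base change of $\pi$.
\end{proof}

\end{document}
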